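\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jp}{\langle t'\rangle}
\newcommand{\ho}{\hat\omega}
\newcommand{\uq}{\underline q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Global existence for wave systems with the weak null condition in Gevrey classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study semilinear wave systems in three space dimensions that satisfy the weak null condition of Lindblad and Rodnianski. We prove global existence for small compactly supported data in every Gevrey class, provided that the asymptotic flow does not contract volume faster than exponentially. This proviso is automatic for complex systems with holomorphic nonlinearity. The asymptotic system may have unbounded solutions and need not be hierarchical. The regularity is optimal: the result holds for a Fourier weight exactly when the weight is at least of Gevrey type. The main technical ingredient is a bootstrap in which the top order energy may grow faster than any power of time.
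\end{abstract}

\maketitle

\section{Introduction}

This paper concerns small solutions of the system
\begin{equation}\label{main}
\Box u=F(u,\partial u),\qquad u|_{t=0}=u_0,\qquad \partial_tu|_{t=0}=u_1
\end{equation}
on $\R^{1+3}$. Here $\Box=-\partial_t^2+\Delta$, the unknown takes values in $\R^m$, and $F$ is real analytic near the origin with $F(u,p)=O(|p|^2)$. We write $F_2$ for the quadratic part of $F(0,p)$.

Our starting point is the work of Lindblad and Tohaneanu \cite{LT1} on a model for Einstein's equations in wave coordinates near a Schwarzschild black hole. Einstein's equations satisfy only the weak null condition, which allows the radiation field to grow. In \cite{LT1} such growth is kept out of the model by a structural assumption near the light cone. The question behind assumptions of this kind is whether the weak null condition itself gives global existence. It arises already for semilinear systems on Minkowski space, and we study it there.

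Let $x=r\omega$, $q=t-r$, $s=\log r$ and $\ho=(1,-\omega)$. The ansatz $\partial u\approx r^{-1}\ho V(s,q,\omega)$ leads to H\"ormander's asymptotic system \cite{Ho}
\begin{equation}\label{asy}
\partial_sV=Q_\omega(V),\qquad Q_\omega(V)=-\tfrac12F_2(\ho V).
\end{equation}
Let $\Phi_s$ be its flow. The \emph{weak null condition} of Lindblad and Rodnianski \cite{LR1} asks that solutions be global and grow at most exponentially, together with their derivatives. We need only first derivatives:
\begin{equation}\tag{WN}\label{WN}
|\Phi_s(v)|+|D\Phi_s(v)|\le Ce^{Cs},\qquad s\ge0,\quad |v|\le1,\quad\omega\in\mathbb S^2 .
\end{equation}
The weak null conjecture asserts that the weak null condition implies global existence for small localized data; see \cite{DP} and \cite[Conjecture 5.3.2]{Ke1}. We also assume, for the same $s,v,\omega$, the volume bound
\begin{equation}\tag{V}\label{V}
\det D\Phi_s(v)\ge e^{-C(1+s)} .
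\end{equation}
This holds if $Q_\omega$ is divergence free, or if the solutions of \eqref{asy} are bounded. Call \eqref{main} \emph{holomorphic} if the unknowns are complex and $F$ is holomorphic. For such systems the bound on $|\Phi_s(v)|$ alone implies both \eqref{WN} and \eqref{V}; see Lemma \ref{criteria}.

We measure the data with a \emph{weight}, that is, a nondecreasing function $\mu$ with $1\le\mu(\lambda)\le C(1+\lambda)^{1/2}$, and we set $\|f\|_\mu=\|e^{\mu(|D|)}f\|_{L^2}$. The upper bound on $\mu$ only serves to allow cutoff functions. Logarithmic weights give Sobolev norms and powers give Gevrey norms. We say that $\mu$ is of \emph{Gevrey type} if
\[
\liminf_{\lambda\to\infty}\frac{\log\mu(\lambda)}{\log\lambda}>0 .
\]

\begin{theorem}\label{intro}
Consider smooth data supported in the unit ball.

\textup{(a)} Let $\mu$ be of Gevrey type, and let \eqref{main} satisfy \eqref{WN} and \eqref{V}. If $\|u_0\|_\mu+\|u_1\|_\mu$ is small enough, then \eqref{main} has a global smooth solution.

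\textup{(b)} There is a holomorphic system, quadratic in $\partial u$ and satisfying \eqref{WN} and \eqref{V}, for which this conclusion fails for every weight that is not of Gevrey type.
\end{theorem}

For holomorphic systems this determines exactly the weights for which the weak null conjecture is true. More precise statements are in Section 3. We do not treat quasilinear terms or curved backgrounds, and we make no claim about real systems that violate \eqref{V}.

The difficulty is that under \eqref{WN} one can expect only $|\partial u|\lesssim t^{-1+\kappa}$ with small $\kappa>0$. The energy inequality then gives the growth $\exp(t^\kappa)$. Part (b) shows that growth of this type really occurs. The asymptotic system omits the angular Laplacian, which matters at angular frequency $t^{1/2}$. Waves of that frequency drift across the outgoing cones and miss the cancellations in \eqref{asy}. We therefore accept the bound $\exp(t^\kappa)$ for a top order Gevrey energy. In a Gevrey norm with half the radius, each extra derivative then costs only a small power of $t$. This makes \eqref{asy} accurate in the smaller norm, and \eqref{asy} returns the decay $t^{-1+\kappa}$.

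Small solutions of \eqref{main} can blow up \cite{J}, and they are global under the null condition \cite{C,Kl2}. Beyond it, global existence is known for Einstein's equations \cite{LR2}, for a scalar quasilinear equation \cite{Al1,L}, and for semilinear systems with special algebraic structure \cite{Al2,KMS}. For a weak null system on Kerr backgrounds see \cite{LT2}. The closest results to ours are due to Keir. He treated hierarchical systems \cite{Ke1}, and systems whose asymptotic solutions are bounded and stable \cite{Ke2}. These theorems hold in Sobolev spaces and include quasilinear terms. Theorem \ref{intro}(a) needs neither a hierarchy nor boundedness, and by (b) no Sobolev theorem can hold in this generality. Kadar \cite{Ka} showed that the conjecture fails when more general undifferentiated terms are allowed.

Several ideas are borrowed. Weak decay is improved along outgoing rays as in \cite{L,LR2,Ke2}. Recovering lost derivatives from a growing high norm is the principle of Nash--Moser arguments such as \cite{Kl1}. Gevrey regularity compensates for transient growth in Landau and inviscid damping \cite{MV,BM}, where it can also be necessary \cite{DM}. The proof of (b) uses Nirenberg's exponential substitution (see \cite{Kl1}) and an Ovsyannikov scale of norms. It detects an instability in the Taylor coefficients of the solution map, as in \cite{BT}.

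The sections are arranged as follows. Section 2 collects standard estimates and criteria for \eqref{V}. Section 3 states the precise theorems and sets up the bootstrap. Section 4 treats perturbations of the asymptotic system. Sections 5 and 6 prove energy and pointwise bounds, and Section 7 closes the bootstrap. Section 8 proves that Gevrey regularity is necessary.

\section{Vector fields and the asymptotic system on Minkowski space}

Set $\jt=2+t$ and $\tau=2+t-r$. Our solutions are supported in $r\le t+1$, where $1\le\tau\le\jt$. Let $Z$ denote any of the translations $\partial_\alpha$, the rotations, the boosts, or the scaling field $t\partial_t+r\partial_r$. For a word $I$ in these fields we write $u_I=Z^Iu$.

For functions supported in $r\le t+1$ we have the Klainerman--Sobolev inequality \cite[Chapter 6]{Ho} and, by integration by parts in $r$, a Hardy inequality:
\begin{equation}\label{KS}
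\jt\tau^{1/2}|f|\le C\sum_{|J|\le2}\|Z^Jf(t)\|_{L^2},\qquad
\|\tau^{-1}f\|_{L^2}\le2\|\partial_rf\|_{L^2}.
\end{equation}
Along the outgoing rays, on which $\tau$ and $\omega$ are constant, we have $\partial_s=r(\partial_t+\partial_r)$. Derivatives tangent to the outgoing cones are bounded by $Cr^{-1}|Zf|$. Hence $V=\frac12(\partial_t-\partial_r)(rf)$ satisfies
\begin{equation}\label{ray}
|r\partial f-\ho V|\le C(|f|+|Zf|),\qquad
\partial_sV=\tfrac12\Delta_\omega f-\tfrac12r^2\Box f .
\end{equation}

Since $Q_\omega$ is quadratic, for $\lambda>0$ we have
\begin{equation}\label{scale}
\Phi_s(\lambda v)=\lambda\Phi_{\lambda s}(v),\qquad D\Phi_s(\lambda v)=D\Phi_{\lambda s}(v).
\end{equation}
So it is enough to check \eqref{WN} and \eqref{V} on any fixed ball. Moreover the exponential rates become arbitrarily small on small balls.

\begin{lemma}\label{criteria}
Both \eqref{WN} and \eqref{V} hold in each of the following cases, where all bounds are uniform in $s\ge0$, $|v|\le1$ and $\omega$.

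\textup{(i)} \eqref{WN} holds and $(\operatorname{div}Q_\omega)(\Phi_s(v))$ is bounded.

\textup{(ii)} $\Phi_s(v)$ is bounded.

\textup{(iii)} The system is holomorphic and $|\Phi_s(v)|\le Ce^{Cs}$.
\end{lemma}

\begin{proof}
By Liouville's formula,
\[
\log\det D\Phi_s(v)=\int_0^s(\operatorname{div}Q_\omega)(\Phi_{s'}(v))\,ds' .
\]
This gives (i), and with Gronwall's inequality also (ii). In case (iii), Cauchy's estimates give \eqref{WN} for $|v|\le1/2$. The integral above is the real part of a holomorphic function of $v$. It vanishes at $v=0$ and is at most $C(1+s)$ for $|v|\le1/2$. By Harnack's inequality it is at least $-C(1+s)$ for $|v|\le1/4$. Now use \eqref{scale}.
\end{proof}

\section{Main Theorem}

\begin{theorem}\label{global}
Assume \eqref{WN} and \eqref{V}, and let $\sigma\ge2$, $A\ge1$, $\kappa>0$. There are $\epsilon_0,C>0$ with the following property. If the data are supported in the unit ball and
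\begin{equation}\label{data}
|\partial_x^\alpha u_0|+|\partial_x^\alpha u_1|\le\epsilon A^{|\alpha|}\,|\alpha|!^{\,\sigma}\quad\text{for all }\alpha,
\end{equation}
with $\epsilon\le\epsilon_0$, then \eqref{main} has a global smooth solution and
\[
|\partial u|\le C\epsilon\jt^{-1+\kappa}\tau^{-1/3}.
\]
Along each outgoing ray there is a solution $V_\infty(s)$ of \eqref{asy}, defined for large $s$, such that $r\partial u=\ho V_\infty(\log r)+O(r^{-1/4})$.
\end{theorem}

If $\mu$ is of Gevrey type then $\mu(\lambda)\ge\lambda^{1/\sigma}-C$ for some $\sigma\ge2$. By Fourier inversion, smallness in $\|\cdot\|_\mu$ then implies \eqref{data}. So Theorem \ref{intro}(a) follows. Data supported in a larger ball are reduced to this case by scaling.

For the converse, let $\cN(\phi,\psi)=-\phi_t\psi_t+\nabla\phi\cdot\nabla\psi$, and consider nine complex unknowns satisfying
\begin{equation}\label{example}
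\begin{gathered}
\Box a=\Box b=\Box f=0,\qquad \Box y=a_ty_t,\qquad \Box z=\cN(z+w_1,z),\\
\Box w_1=a_t\,\partial_tw_0,\qquad \Box w_2=b_t\,\partial_tw_0,\\
\Box w_3=b_t\,\partial_tw_1-a_t\,\partial_tw_2,\qquad \Box w_0=y_t\,\partial_tw_3+f_t^2 .
\end{gathered}
\end{equation}
Use the same letters for the asymptotic variables, and a dot for $-2\partial_s$. Then $a,b,f,z$ are constant, and
\[
\dot y=ay,\quad \dot w_1=aw_0,\quad \dot w_2=bw_0,\quad \dot w_3=bw_1-aw_2,\quad \dot w_0=yw_3+f^2 .
\]
The quantity $bw_1-aw_2$ is conserved. So the system can be integrated in the order $y,w_3,w_0,w_1,w_2$, and its solutions grow at most exponentially. By Lemma \ref{criteria}(iii), both \eqref{WN} and \eqref{V} hold. Theorem \ref{intro}(b) is therefore a consequence of the following result, proved in Section 8.

\begin{theorem}\label{sharp}
Let $\mu$ be a weight. Suppose that for some $\epsilon>0$, all smooth data for \eqref{example} that are supported in the unit ball and have $\mu$-norm at most $\epsilon$ yield global smooth solutions. Then $\mu$ is of Gevrey type.
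\end{theorem}

We now set up the bootstrap for Theorem \ref{global}. Decreasing $\kappa$, we may assume that
\begin{equation}\label{param}
\beta:=7\kappa,\qquad \delta:=(4\sigma+30)\kappa\le\tfrac1{30}.
\end{equation}
Let $c_n(\rho)=\rho^n/n!^{\,\sigma}$ and $\rho=\rho(t)=\rho_0\jt^{-\beta}$, where $\rho_0\le1$ is fixed in Lemma \ref{initial}. Put
\[
e_n=\max_{|I|=n}\|\partial u_I(t)\|_{L^2},\qquad \bar e_n=\sum_{k=0}^4e_{n+k},\qquad
d_n=\max_{|I|=n}\sup_x\ \jt\tau^{1/3}|\partial u_I| .
\]
Fix any time $T_1$ and an integer $N\ge4\langle T_1\rangle^\kappa$. Our norms are
\[
\cA=\sum_{n\le N}c_n(\rho)d_n,\quad
\cE=\sum_{n\le N}c_n(\rho)e_n,\quad
\cB=\sum_{n\le N}c_n(\rho)\bar e_n,\quad
\cH=\sum_{n\le2N}c_n(2\rho)e_n .
\]
These sums are finite, so they are continuous in $t$ while the solution is smooth. Assume that the solution is smooth on $[0,T]$, where $T\le T_1$, and that
\begin{equation}\label{boot}
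\cA(t)\le K\epsilon\jt^\kappa,\qquad 0\le t\le T .
\end{equation}
In Sections 5--7 the constants $C$ are independent of $K,N,T$ and $\epsilon$, and $\epsilon$ is small depending on $K$ but not on $N$ or $T$.

Lemma \ref{initial} gives $\cA(0)\le C\epsilon$. Theorem \ref{improve} shows that \eqref{boot} implies $\cA\le C\epsilon\jt^\kappa$. We take $K$ larger than twice these constants. A smooth solution can be continued as long as $|u|+|\partial u|$ stays small, and \eqref{boot} guarantees this. By continuity, the solution exists and satisfies \eqref{boot} on $[0,T_1]$. Since $T_1$ is arbitrary, this proves global existence and the decay bound. The asymptotic formula is proved at the end of Section 7.

\section{Estimates for perturbations of the asymptotic system}

The hypotheses \eqref{WN} and \eqref{V} are used only through the following result.

\begin{theorem}\label{ODE}
Let $\kappa>0$. There are $\eta_0,C>0$, independent of $\omega$, with the following property. Suppose that on an interval $[0,s_1)$
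\[
\partial_sV=Q_\omega(V)+R,\qquad |V(0)|\le\eta,\qquad |R(s)|\le\eta e^{-s/2},\qquad \eta\le\eta_0 .
\]
Let $U(s,s')$ be the propagator of $\partial_sW=DQ_\omega(V)W$. Then
\[
|V(s)|\le C\eta e^{\kappa s},\qquad |U(s,s')|\le Ce^{\kappa s},\qquad 0\le s'\le s<s_1 .
\]
If $s_1=\infty$, then $|V(s)-\Phi_s(v_\infty)|\le C\eta e^{-s/4}$ for some $v_\infty$.
\end{theorem}

\begin{proof}
By Cramer's rule, \eqref{WN} and \eqref{V} bound $(D\Phi_s)^{-1}$ exponentially. Variation of constants gives
\[
D^2\Phi_s=D\Phi_s\int_0^s(D\Phi_{s'})^{-1}D^2Q_\omega(D\Phi_{s'}\,\cdot\,,D\Phi_{s'}\,\cdot\,)\,ds' .
\]
Let $\kappa'=\min(\kappa/2,1/8)$. By \eqref{scale}, on a small enough ball we have
\[
|D\Phi_s|+|(D\Phi_s)^{-1}|+|D^2\Phi_s|\le Ce^{\kappa's}.
\]
Solve $\partial_sv=(D\Phi_s(v))^{-1}R$ with $v(0)=V(0)$. Then $|\partial_sv|\le C\eta e^{(\kappa'-1/2)s}$, so $|v|\le C\eta$ and $v$ stays in the ball. By uniqueness, $V(s)=\Phi_s(v(s))$. Since $\Phi_s(0)=0$, this gives the bound for $V$. It also gives the last assertion, with $v_\infty=\lim v(s)$.

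The matrix $X(s)=D\Phi_s(v(s))$ satisfies $\partial_sX=DQ_\omega(V)X+E$, where $E=D^2\Phi_s(v)(\partial_sv,\cdot)$. If $W$ solves the linearized equation, then $\widetilde W=X^{-1}W$ solves $\partial_s\widetilde W=-X^{-1}E\widetilde W$. The coefficient is $O(\eta e^{(3\kappa'-1/2)s})$, which is integrable. Hence $|U(s,s')|\le C|X(s)||X(s')^{-1}|\le Ce^{\kappa s}$.
\end{proof}

\section{Commuting with vector fields}

Write $p_I=(u_I,\partial u_I)$ and $p=p_\emptyset$.

\begin{lemma}\label{initial}
If $\rho_0$ is small enough, then $\cA(0)+\cE(0)+\cH(0)\le C\epsilon$.
\end{lemma}

\begin{proof}
The function $p$ solves a system $\partial_tp=\sum_jA^j\partial_jp+G(p)$, with constant $A^j$, analytic $G$ and $G(0)=0$. For space-time multi-indices $\alpha=(\alpha_0,\alpha')$ let
\[
P_n=\sum_{|\alpha|\le n}\frac{\rho_1^{\alpha_0}\rho_2^{|\alpha'|}}{|\alpha|!^{\,\sigma}}\sup_x|\partial^\alpha p(0,x)| .
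\]
By the Leibniz rule this norm is submultiplicative. If $\rho_2$ is small, the terms with $\alpha_0=0$ sum to at most $C\epsilon$. We use the equation in the other terms. As long as $P_{n-1}$ is small, this gives
\[
P_n\le C\epsilon+C(\rho_1/\rho_2)P_n+C\rho_1P_{n-1}.
\]
For $\rho_1\ll\rho_2$ we get $P_n\le C\epsilon$ for all $n$ by induction.

The fields $Z$ have affine coefficients. So for $t=0$ and $|x|\le1$, a word of length $n$ is a sum of derivatives of order $k\le n$ whose coefficients have total size at most $C^nn^{n-k}$. Since $n^{n-k}k!\le e^nn!$, we obtain $|p_I(0)|\le\epsilon\,C^{n+1}n!^{\,\sigma}$ for $|I|=n$. The lemma follows.
\end{proof}

Expand $F=\sum_{k\ge2}F_k(p,\dots,p)$, where $F_k$ is a $k$-linear form of norm at most $C^k$. Since $F=O(|\partial u|^2)$, we can arrange that the first two arguments of $F_k$ involve only the component $\partial u$. The commutators $[Z,\partial]$ are constant combinations of translations, and $\Box Z=(Z+c)\Box$ with $c\in\{0,2\}$. By induction on $|I|$ we get
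\begin{equation}\label{comm}
\Box u_I=\sum_{k\ge2}\ \sum_{I_0,\dots,I_k}F_k^{I_0}(p_{I_1},\dots,p_{I_k}).
\end{equation}
The inner sum runs over all ways of distributing the letters of $I$ among $k+1$ subwords. The forms $F_k^{I_0}$ have constant coefficients and norm at most $C^k(Ck)^{|I_0|}$, and $F_k^\emptyset=F_k$. Their first two arguments again involve only derivatives.

Let $n=|I|$ and $n_i=|I_i|$. The number of distributions with given lengths is $\mathfrak m=n!/(n_0!\cdots n_k!)$. Since $\sigma\ge2$,
\begin{equation}\label{alg}
\mathfrak m\,c_n(\rho)\le\mathfrak m^{-1}\prod_{i=0}^kc_{n_i}(\rho).
\end{equation}
Suppose that $n_j$ is the largest of $n_1,\dots,n_k$. Adding the other parts to $n_j$ one at a time, and using $\binom{l+l'}{l'}\ge2^{l'}$ for $l\ge l'$, we see that $\mathfrak m\ge\prod_{i\ne0,j}2^{n_i}$. Therefore
\begin{equation}\label{tame}
\mathfrak m\,c_n(2\rho)\le c_{n_0}(2\rho)\,c_{n_j}(2\rho)\prod_{i\ne0,j}c_{n_i}(\rho).
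\end{equation}
The sum over $n_0$ is harmless, because $\sum_{n_0}c_{n_0}(2\rho)(Ck)^{n_0}\le e^{2Ck}$.

\begin{theorem}\label{energy}
Under \eqref{boot} we have $\cH\le C\epsilon\exp(\jt^\kappa)$ and $\cE\le C\epsilon\jt^{2\kappa}$.
\end{theorem}

\begin{proof}
By the definition of $d_n$ and integration in $r$ from $r=t+1$,
\begin{equation}\label{low}
|\partial u_I|\le\jt^{-1}\tau^{-1/3}d_n,\qquad |p_I|\le C\jt^{-1}\tau^{2/3}d_n\le C\jt^{-1/3}d_n .
\end{equation}
Consider a term of \eqref{comm} with $n\le2N$, and choose $j$ as above. The other lengths $n_i$, $i\ge1$, are at most $N$. We estimate the $j$-th factor in $L^2$ and the others by \eqref{low}. If $j\ge3$ we use the Hardy inequality $\|\tau^{-1}p_{I_j}\|_{L^2}\le Ce_{n_j}$. The first two factors absorb the extra $\tau$, since $\tau\cdot\jt^{-2}\tau^{-2/3}\le\jt^{-5/3}$. In every case the $L^2$ norm of the term is at most
\[
C^k(Ck)^{n_0}\jt^{-1-(k-2)/3}\,e_{n_j}\prod_{i\ne0,j}d_{n_i}.
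\]
By \eqref{boot}, $\jt^{-1/3}\cA$ is small. So \eqref{tame} gives
\[
\sum_{n\le2N}c_n(2\rho)\max_{|I|=n}\|\Box u_I\|_{L^2}
\le\jt^{-1}\cA\cH\sum_{k\ge2}kC^k(\jt^{-1/3}\cA)^{k-2}\le C\jt^{-1}\cA\cH .
\]
We apply the energy inequality to each $u_I$ and use that $\rho$ is decreasing. This yields
\[
\cH(t)\le C\epsilon+CK\epsilon\int_0^t\jp^{\kappa-1}\cH(t')\,dt' ,
\]
and Gronwall's inequality proves the first bound.

For $n\le N$ we estimate all factors by \eqref{low} and use \eqref{alg}:
\[
\sum_{n\le N}c_n(\rho)\max_{|I|=n}\|\Box u_I\|_{L^2}\le C\cA^2\jt^{-2}\|\tau^{-2/3}\|_{L^2(r\le t+1)}\le C\jt^{-1}\cA^2 .
\]
Hence $\cE\le C\epsilon+CK^2\epsilon^2\jt^{2\kappa}$.
\end{proof}

\section{Pointwise decay}

We now combine the two bounds of Theorem \ref{energy} to control four more vector fields.

\begin{theorem}\label{decay}
Under \eqref{boot} we have
\begin{equation}\label{B}
\cB\le C\epsilon\jt^\delta .
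\end{equation}
Moreover, for $|I|=n$ and $|J|\le2$,
\begin{equation}\label{weak}
|\partial Z^Ju_I|\le C\jt^{-1}\tau^{-1/2}\bar e_n,\qquad |Z^Ju_I|\le C\jt^{-1}\tau^{1/2}\bar e_n .
\end{equation}
\end{theorem}

\begin{proof}
If $l=n+k$ with $0\le k\le4$, then $c_n(\rho)\le\rho^{-4}(1+l)^{4\sigma}c_l(\rho)$. Let $l_0=4\jt^\kappa$, so that $l_0\le N$. The terms of $\cB$ with $l\le l_0$ contribute at most $C\rho^{-4}l_0^{4\sigma}\cE$.

For $l>l_0$ we write $c_l(\rho)=2^{-l}c_l(2\rho)$ and use
\[
(1+l)^{4\sigma}2^{-l}\le C2^{-l_0/2}\le C\exp(-\jt^\kappa).
\]
Since $l\le N+4\le2N$, these terms contribute at most $C\rho^{-4}\exp(-\jt^\kappa)\cH$. By Theorem \ref{energy}, the total is at most $C\epsilon\jt^{4\beta+4\sigma\kappa+2\kappa}$, which is \eqref{B}.

The first bound in \eqref{weak} is \eqref{KS}. The second follows by integration in $r$.
\end{proof}

\section{Improved bounds for the lower order norms}

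\begin{theorem}\label{improve}
Under \eqref{boot} we have $\cA\le C\epsilon\jt^\kappa$.
\end{theorem}

\begin{proof}
Let $\cW=\{\jt\ge2\tau^2,\ \tau\ge1\}$. In this region $1\le\jt/2\le r\le\jt$. Each outgoing ray enters $\cW$ when $\jt=2\tau^2$, and then stays there. Set
\[
V_I=\tfrac12(\partial_t-\partial_r)(ru_I),\qquad v_n(t)=\max_{|I|=n}\ \sup_{x:\,(t,x)\in\cW}\tau^{1/3}|V_I| .
\]
By \eqref{ray} and \eqref{weak}, in $\cW$ we have
\begin{equation}\label{err}
|V_I|\le C\tau^{-1/2}\bar e_n,\qquad
\tau^{1/3}\big(|r\partial u_I-\ho V_I|+|\Delta_\omega u_I|\big)\le C\jt^{-7/12}\bar e_n .
\end{equation}
Outside $\cW$ we have $\tau^{-1/6}\le C\jt^{-1/12}$, and we use \eqref{weak} directly. Therefore
\begin{equation}\label{dn}
d_n\le Cv_n+C\jt^{-1/12}\bar e_n .
\end{equation}

\emph{The transport equations.} By \eqref{ray} and \eqref{comm}, in $\cW$ we have
\begin{equation}\label{transport}
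\partial_sV_I=-\tfrac12\sum_{I_0,I_1,I_2}F_2^{I_0}(\ho V_{I_1},\ho V_{I_2})+R_I .
\end{equation}
The remainder $R_I$ consists of $\frac12\Delta_\omega u_I$, the errors made in replacing $r\partial u_{I_i}$ by $\ho V_{I_i}$, and the terms with $k\ge3$. Let $r_n$ be defined like $v_n$, with $R_I$ in place of $V_I$. We use \eqref{err} for the first two types of terms and \eqref{low} for the third. With \eqref{alg}, \eqref{B} and \eqref{param} we get
\begin{equation}\label{R}
\sum_{n\le N}c_n(\rho)r_n\le C\jt^{-7/12}(\cB+\cB^2)+C\jt^{-5/6}\cA^3\le C\epsilon\jt^{-1/2}.
\end{equation}

\emph{Order zero.} For $V=V_\emptyset$, equation \eqref{transport} reads $\partial_sV=Q_\omega(V)+R_\emptyset$. Let $s_0\ge0$ be the value of $s$ at which a given ray enters $\cW$. Then $e^{s-s_0}\le\jt$. By \eqref{err}, \eqref{B} and \eqref{R},
\[
|V(s_0)|\le C\epsilon\tau^{2\delta-1/2}\le C\epsilon\tau^{-1/3},\qquad
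|R_\emptyset|\le C\epsilon\tau^{-1/3}e^{-(s-s_0)/2}.
\]
Theorem \ref{ODE}, with $\eta=C\epsilon\tau^{-1/3}$, gives
\begin{equation}\label{zero}
v_0\le C\epsilon\jt^\kappa,\qquad |U(s,s')|\le C\jt^\kappa\quad(s_0\le s'\le s).
\end{equation}

\emph{Higher orders.} Let $n\ge1$. The two terms of \eqref{transport} with $I_1=I$ or $I_2=I$ add up to $DQ_\omega(V)V_I$. Call the sum of the other quadratic terms $G_I$, and define $g_n$ like $v_n$ with $G_I$ in place of $V_I$. Put
\[
\cV=\sum_{1\le n\le N}c_n(\rho)v_n .
\]
In each term of $G_I$, either $I_1$ and $I_2$ are both nonempty, or $I_0$ is nonempty. In the second case the sum over $n_0\ge1$ gains a factor $\rho$. So \eqref{alg} gives
\begin{equation}\label{G}
\sum_{1\le n\le N}c_n(\rho)g_n\le C\cV^2+C\rho(v_0+\cV)^2\le C(\cV^2+\rho v_0^2).
\end{equation}

Let $\chi$ be a smooth function of $\jt/\tau^2$ that vanishes below $2$ and equals $1$ above $4$. Then $|\partial_s\chi|\le C$. At the points of $\cW$ where $\chi\ne1$, \eqref{err} gives $\tau^{1/3}|V_I|\le C\jt^{-1/12}\bar e_n$. We apply Duhamel's formula to $\chi V_I$ along each ray, where $ds=dt/r$. By \eqref{zero},
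\[
v_n(t)\le C\jt^{-1/12}\bar e_n(t)+C\jt^\kappa\int_0^t\big(g_n+r_n+\jp^{-1/12}\bar e_n\big)(t')\,\frac{dt'}{\jp}.
\]
We multiply by $c_n(\rho(t))$ and sum. Since $n\ge1$, the shrinking of the radius gives the gain
\[
c_n(\rho(t))\le\big(\jp/\jt\big)^\beta c_n(\rho(t')),\qquad t'\le t .
\]
Set $\cM=\jt^\beta\cV$. We use \eqref{B}, \eqref{R}, \eqref{zero}, \eqref{G} and the inequality $\beta+\delta<1/12$ to obtain
\[
\cM(t)\le C_1\epsilon\jt^{3\kappa}+C_1\jt^\kappa\int_0^t\jp^{-1-\beta}\cM(t')^2\,dt' .
\]
Since $\beta=7\kappa$, the function $\jp^{-1-\beta+6\kappa}$ is integrable. For small $\epsilon$, a continuity argument therefore gives $\cM\le2C_1\epsilon\jt^{3\kappa}$. In particular $\cV\le C\epsilon$. Finally, \eqref{dn} gives
\[
\cA\le C\big(v_0+\cV+\jt^{-1/12}\cB\big)\le C\epsilon\jt^\kappa .\qedhere
\]
\end{proof}

The solution is now known to be global, so the order zero argument applies on entire rays. The last assertion of Theorem \ref{ODE} and \eqref{err} give the asymptotic formula, with $V_\infty(s)=\Phi_{s-s_0}(v_\infty)$. This completes the proof of Theorem \ref{global}.

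\section{Gevrey regularity is necessary}

In this section we prove Theorem \ref{sharp}. We first show that global existence bounds the Picard iterates of $w_1$. We then show that at angular frequency $r^{1/2}$ these iterates must grow, because the angular Laplacian destroys the conservation of $bw_1-aw_2$.

Let $q_j=-1+j/10$. We fix real functions $\chi,h,h_1$ of Gevrey class $3/2$ as follows. The function $\chi$ is supported in $(-1,-1/2)$ and equals $1$ on $[q_1,q_4]$. The functions $h,h_1\ge0$ are nonzero and are supported in $(q_1,q_2)$ and $(q_3,q_4)$ respectively. Compactly supported functions of Gevrey class $3/2$ have finite $\mu$-norm.

\subsection{The coefficients}
For small $\gamma\in(0,1)$, take the radial free waves
\[
a=-2\gamma q\chi(q)/r,\qquad b=-\gamma q^2\chi(q)/r,\qquad \psi=\chi(q)/r .
\]
Let $\uq=t+r$. For $q_1\le q\le q_4$, the function $y=Y/r$ solves $\Box y=a_ty_t$ exactly when
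\[
(\uq-q)\,\partial_q\partial_{\uq}Y=\gamma(\partial_q+\partial_{\uq})Y .
\]
This equation is solved by the distribution $(\uq-c)^\gamma(q-c)_+^{-\gamma}$, for any $c$. We take
\begin{equation}\label{Y}
Y=\int_{c<q}h(c)\Big(\frac{\uq-c}{q-c}\Big)^\gamma dc=\int_0^\infty h(q-\xi)\Big(1+\frac{2r}\xi\Big)^\gamma d\xi .
\end{equation}
This function vanishes for $q\le q_1$ and is of Gevrey class $3/2$. Let $y^0$ be the solution of $\Box y=a_ty_t$ with the Cauchy data of $\chi(q)Y/r$. By finite speed of propagation, $y^0=Y/r$ for $q\le q_4$. For $q_3\le q\le q_4$ we have
\begin{equation}\label{H}
H:=\partial_tY=-2\gamma r\int h(c)\,(q+2r-c)^{\gamma-1}(q-c)^{-\gamma-1}\,dc .
\end{equation}

\subsection{The source}
Let $\ell$ be a large integer, $T=\ell(\ell+1)$ and $P_\ell=(\omega_1+i\omega_2)^\ell$. Then $\Delta_\omega P_\ell=-TP_\ell$ and $\sup|P_\ell|=1$. Put $G(q)=T^{-2}e^{iT^2q}h_1(q)$. Let $f_2=\overline{G(q)}/r$, and let $f_1=G_1(t,r)P_\ell/r$ be the free wave with the Cauchy data of $G(q)P_\ell/r$.

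Since $\Box(GP_\ell/r)=-Tr^{-3}GP_\ell$, the energy inequality gives $\|\partial_t(G_1-G)\|_{L^2(dr)}\le C/T$. Hence, uniformly in $t$,
\begin{equation}\label{source}
\big\|\partial_tG_1\,\overline{G'}-h_1^2\big\|_{L^2(dr)}\le C/T .
\end{equation}
Each Cauchy datum $\phi$ of $f_1$ or $f_2$ satisfies $|\partial^\alpha\phi|\le C^{|\alpha|+1}T^{2|\alpha|}|\alpha|!^{3/2}$. Thus $\|\exp(c|T^{-2}D|^{2/3})\phi\|_{L^2}\le C$ for some $c>0$. For large $T$ and $\lambda\ge T^9$ we have $\mu(\lambda)\le c(\lambda/T^2)^{2/3}$. Therefore
\[
\|\phi\|_\mu\le Ce^{\mu(T^9)} .
\]

\subsection{A consequence of global existence}
For complex parameters $\zeta,\zeta_0,\zeta_1,\zeta_2$, we solve \eqref{example} with $a,b$ as above,
\[
y=\zeta y^0,\qquad f=\zeta_1f_1+\zeta_2f_2,
\]
zero data for the $w_j$, and the data of $-\log(1-\zeta_0\psi)$ for $z$. We fix $\gamma$ and then $\eta>0$, both independent of $T$, so that these data have norm at most $\epsilon$ whenever
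\[
|\zeta|,|\zeta_0|\le\eta,\qquad |\zeta_1|,|\zeta_2|\le\eta e^{-\mu(T^9)} .
\]
From now on constants may depend on $\gamma$ and $\eta$, but not on $T$ or on the index $k$ below.

The $w_j$ solve a linear system. They are entire in $(\zeta,\zeta_1,\zeta_2)$ and homogeneous of degree two in $(\zeta_1,\zeta_2)$. Let $\Psi$ solve the linear equation $\Box\Psi=\cN(w_1,\Psi)$ with the data of $\psi$. It is also entire in $(\zeta,\zeta_1,\zeta_2)$. The function $e^{-z}$ solves the same linear equation, so
\[
e^{-z}=1-\zeta_0\Psi .
\]
By hypothesis $z$ is global, so the right side never vanishes when $|\zeta_0|\le\eta$. Hence $|\Psi|\le1/\eta$ everywhere.

Let $w_j^k$ and $\Psi^k$ be the coefficients of $\zeta^k\zeta_1\zeta_2$ in $w_j$ and $\Psi$. By homogeneity and Cauchy's estimates,
\begin{equation}\label{Psi}
\Box\Psi^k=\cN(w_1^k,\psi),\qquad |\Psi^k|\le\eta^{-k-3}e^{2\mu(T^9)} .
\end{equation}
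The functions $a,b,y^0,f_2,\psi$ are radial. So $w_j^k=W_j^k(t,r)P_\ell/r$, and $\Psi^k$ is a radial function times $P_\ell$. By finite speed of propagation, all of these vanish for $q\le q_3$ and near $q=q_3$.

We now write $r=Te^s$, and work on the rectangle $\mathcal R=[q_3,q_4]\times[0,1]$ in the variables $(q,s)$. A \emph{test function} is a smooth function on $\mathcal R$ that vanishes near the three sides other than $q=q_3$. For $1\le\nu\le3$ define
\[
\|\varphi\|_\nu=\sum_\alpha\frac{\nu^{|\alpha|}}{\alpha!^2}\sup_{\mathcal R}|\partial^\alpha\varphi|,\qquad
[W]_\nu=\sup\Big|\int_{\mathcal R}W\varphi\,dq\,ds\Big| ,
\]
where the last supremum is over test functions with $\|\varphi\|_\nu\le1$.

The norm $\|\cdot\|_\nu$ is submultiplicative, and $\|\partial\varphi\|_{\nu-\theta}\le C\theta^{-2}\|\varphi\|_\nu$. The map $\varphi\mapsto\int_q^{q_4}\varphi$ is bounded and preserves test functions. So if $W$ vanishes near $q=q_3$ and $\partial_q^{-1}=\int_{q_3}^q$, duality gives
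\begin{equation}\label{rules}
[\phi W]_\nu\le\|\phi\|_\nu[W]_\nu,\qquad [\partial W]_\nu\le C\theta^{-2}[W]_{\nu-\theta},\qquad [\partial_q^{-1}W]_\nu\le C[W]_\nu .
\end{equation}
On a small complex neighborhood of $\mathcal R$, independent of $T$, each factor in \eqref{H} has small argument. So $H$ is holomorphic there, with $|H|\ge T^\gamma/C$. By Cauchy's estimates,
\begin{equation}\label{Hinv}
\|H^{-1}\|_3\le CT^{-\gamma}.
\end{equation}

For $q_3\le q\le q_4$ we have $\psi=1/r$. There \eqref{Psi} gives $\partial_rw_1^k=-r^2\Box\Psi^k$, and so
\[
w_1^k(t,r)=\int_r^{t-q_3}r'^2\,\Box\Psi^k(t,r')\,dr' .
\]
We pair this with a test function and integrate by parts twice. There are no boundary terms, and the angular Laplacian contributes a factor $T$. With $\mathcal K(\nu)=\sup_k\eta^k[W_1^k]_\nu$, we conclude that
\begin{equation}\label{start}
\mathcal K(1)\le CT^Ce^{2\mu(T^9)} .
\end{equation}

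\subsection{The recursion}
On $\mathcal R$ we have $r^2\Box(WP_\ell/r)=(\cD W)P_\ell$, where
\[
\cD=-2\partial_q\partial_s+\cD_0,\qquad \cD_0=-e^{-s}\big(1-T^{-1}(\partial_s^2-\partial_s)\big).
\]
Let $g=-2\gamma$. The equations for the $w_j$ become
\begin{gather*}
\cD W_1^k=g\,\partial_qW_0^k,\qquad \cD W_2^k=gq\,\partial_qW_0^k,\qquad
\cD W_3^k=g\,(q\,\partial_qW_1^k-\partial_qW_2^k),\\
\cD W_0^{k+1}=H\,\partial_qW_3^k,\qquad \cD W_0^0=2\,\partial_tG_1\,\overline{G'} .
\end{gather*}
We apply $\cD$ to the third equation. Since $[\cD,\partial_q]=0$ and $[\cD,q]=-2\partial_s$, the first two equations give
\[
\cD^2W_3^k=g\big(-2\partial_s\partial_qW_1^k-g\,\partial_qW_0^k\big)=-g\,\cD_0W_1^k .
\]
The right side would vanish in the asymptotic system, which omits $\cD_0$. Here it lets us solve for each iterate in terms of the next:
\[
W_1^k=g^{-2}e^s\,\cD^2\,\partial_q^{-1}H^{-1}\cD\,\partial_q^{-1}\cD\,W_1^{k+1}+T^{-1}(\partial_s^2-\partial_s)W_1^k .
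\]
This formula contains at most eight derivatives. By \eqref{rules} and \eqref{Hinv},
\begin{equation}\label{rec}
\mathcal K(\nu)\le C\theta^{-16}T^{-\gamma}\,\mathcal K(\nu-\theta),\qquad 1\le\nu-\theta<\nu\le2 .
\end{equation}
Take $n=\lfloor T^{\gamma/17}\rfloor$ and $\theta=1/n$. For large $T$ the factor in \eqref{rec} is at most $1/e$. After $n$ steps we get $\mathcal K(2)\le e^{-n}\mathcal K(1)$.

On the other hand,
\[
2\,\partial_tG_1\,\overline{G'}=g^{-1}\cD\,\partial_q^{-1}\cD\,W_1^0 .
\]
We pair the left side with a fixed test function $\varphi\ge0$ of Gevrey class $3/2$ such that $\int h_1^2\varphi>0$. By \eqref{source}, the modulus of the result is bounded below as $T\to\infty$. Hence, by \eqref{rules} and \eqref{start},
\begin{equation}\label{final}
1\le C[W_1^0]_2\le CT^C\exp\big(2\mu(T^9)-n\big).
\end{equation}
It follows that $\mu(T^9)\ge T^{\gamma/18}$ for all large $T=\ell(\ell+1)$. Since $\mu$ is nondecreasing, it is of Gevrey type. This proves Theorem \ref{sharp}. \qed

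\begin{remark}
Sobolev regularity is not enough even when the asymptotic solutions are polynomials in $s$, as they are for Einstein's equations. Replace the equation for $y$ in \eqref{example} by the chain $\Box y_0=0$, $\Box y_j=a_t\,\partial_ty_{j-1}$ for $1\le j\le34$, and put $y=y_{34}$. The asymptotic solutions are then polynomials in $s$. In place of \eqref{Y} use the terms of its Taylor series in $\gamma$,
\[
Y_j=\frac{\gamma^j}{j!}\int_{c<q}h(c)\log^j\Big(\frac{\uq-c}{q-c}\Big)\,dc ,
\]
all multiplied by $\zeta$. Now $H=\partial_tY_{34}$, and \eqref{Hinv} and \eqref{rec} hold with $(\log T)^{-33}$ in place of $T^{-\gamma}$. So \eqref{final} holds with $n=\lfloor\log^2T\rfloor$. This forces $\mu(T^9)\ge\frac13\log^2T$ for large $T$, which is false for every Sobolev weight.
\end{remark}

\end{document}
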